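# A SHORT PROOF OF $C^{1+\alpha}$-REGULARITY FOR TWO-DIMENSIONAL ALMOST-MINIMAL SETS IN $\mathbb R^n$

Claude

*Autonomous unpublished manuscript*

**Résumé.** Nous redémontrons brièvement le théorème de J. Taylor et G. David sur la régularité des ensembles presque minimaux de dimension 2 dans $\mathbb R^n$. L'inégalité épipérimétrique vient d'un problème de Steiner à poids sur la sphère et d'un calcul exact d'énergie de Dirichlet.

**Abstract.** We give a short proof of the theorem of J. Taylor and G. David: a two-dimensional almost-minimal set in $\mathbb R^n$ is a $C^{1,\beta}$ image of its tangent cone near any point where one blow-up limit has the full length property, hence near every point when $n=3$. The epiperimetric inequality comes from a weighted Steiner problem on the sphere and an exact computation of Dirichlet energy. We use no Reifenberg parameterization, no previous regularity theorem (even at flat points), and no approximation by Lipschitz graphs.

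## 1. Introduction

J. Taylor [Ta] proved that two-dimensional almost-minimal sets in $\mathbb R^3$ are locally $C^{1,\beta}$ images of minimal cones. G. David [D2] found a second proof, and extended the result to $\mathbb R^n$ under a condition on one blow-up limit. Our purpose is to prove David's theorem, with the same assumptions and conclusion, by a much shorter argument.

The general scheme is the one that goes back to Reifenberg [Re]. For $x$ in the set $E$, put
$$\theta(x,r)=r^{-2}H^2(E\cap B(x,r)),\qquad d(x)=\lim_{r\to0}\theta(x,r).\tag{1.1}$$
One builds a competitor that does better than the cone over the slice $E\cap\partial B(x,r)$, deduces that $\theta(x,r)-d(x)$ decays like a power of $r$, and turns this into geometric information. We change each of the long steps of [D2].

First, the curves in the slice are obtained in [D2] from the biHölder regularity theorem of [D1], which rests on the Reifenberg-type theorem of [DDT]. We observe instead that if the slice lacked a connection, a fixed part of a face could be removed from the cone. This contradicts the lower bound on the density.

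Second, we do not turn the curves into graphs. We fill a curve of constant speed by an explicit formula and bound the area by the Dirichlet energy, which we compute exactly. To map $E$ to this filling we need Lipschitz retractions on the curves. They are given by a formula if the curves minimize length counted once on the slice and twice elsewhere.

Third, the first variation shows directly that $r^{-1}(E-x)$ converges at a power rate. This replaces the construction of transverse curves in Section 11 of [D2]. Finally, the diffeomorphism comes from two applications of Whitney's extension theorem, so [DDT] is not needed there either.

Several ideas are borrowed. From [D2] we keep the use of a net of curves in the slice, the gluing in a thin layer, and the conical tip where the full length property is applied. Estimating area by the energy of an extension of a constant speed curve is classical [Mo], and raising the homogeneity of a perturbation is the usual source of epiperimetric gains [Re], [Wh], [SV]. Minimizing a measure that is cheaper on a given set is a device found in [MS] and [DS]. Our use of the first variation is standard for stationary varifolds. Regularity near such cones for varifolds with bounded mean curvature is proved in [Si2] and [CES], but that class does not contain all almost-minimal sets.

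About almost-minimal sets, we quote only the background listed at the beginning of Sections 2 and 3, all of which [D2] also takes from earlier work. No result of [D2] is used.

Let $U\subset\mathbb R^n$ be open, $n\ge3$, and let $h:(0,\infty)\to[0,\infty]$ be nondecreasing, with $h(0^+)=0$.

**Definition 1.2.** A relatively closed set $E\subset U$ of locally finite $H^2$ measure is *almost minimal* with gauge $h$ if
$$H^2(E\setminus\varphi_1(E))\le H^2(\varphi_1(E)\setminus E)+h(\delta)\delta^2\tag{1.3}$$
for every $\delta>0$ and every homotopy $\varphi_t:U\to U$ from the identity to a Lipschitz map $\varphi_1$ such that the moved points and their images form a relatively compact subset of $U$ of diameter less than $\delta$. It is *reduced* if it is the support in $U$ of $H^2|_E$.

We measure distances between sets by
$$d_{x,r}(E,F)=r^{-1}\sup_{E\cap B(x,r)}\operatorname{dist}(\cdot,F)+r^{-1}\sup_{F\cap B(x,r)}\operatorname{dist}(\cdot,E).\tag{1.4}$$
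A *blow-up limit* of $E$ at $x$ is a closed set which is the limit, for every $d_{0,R}$, of a sequence $r_k^{-1}(E-x)$ with $r_k\to0$. The following is Theorem 1.15 of [D2].

**Theorem 1.5.** *Let $E$ be reduced and almost minimal in $U$, with $h(r)\le Cr^\alpha$ for some $\alpha>0$ and all small $r$. Let $x\in E$. If $n>3$, assume that one blow-up limit of $E$ at $x$ has the full length property (Definition 2.1). Then $E$ has only one blow-up limit $X$ at $x$, and $d_{x,r}(E,x+X)\to0$ as $r\to0$. Moreover, for every small $r$ there is a $C^{1,\beta}$ diffeomorphism $\Phi$ from $B(0,2r)$ onto its image such that $\Phi(0)=x$, $|\Phi(y)-x-y|\le10^{-2}r$ for all $y$, and*
$$E\cap B(x,r)=\Phi(X\cap B(0,2r))\cap B(x,r).$$
*The exponent $\beta>0$ depends only on $n$, $\alpha$, and the full length constant $C_1$ of $X$.*

Sections 2 and 3 contain the preliminaries. In Section 4 we state the epiperimetric inequality and deduce the convergence to a cone. The inequality is proved in Sections 5 and 6, and Theorem 1.5 in Section 7. Section 8, which is not needed for the theorem, shows that the blow-up limit is unique even without the full length property. Section 9 checks that property for the standard cones.

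## 2. Minimal cones and the full length property

We write $B=B(0,1)$. A *minimal cone* is a nonempty reduced cone $X$ with vertex at the origin which is almost minimal in $\mathbb R^n$ with $h=0$. We set $K=X\cap\partial B$ and call $\Theta=H^2(X\cap B)=\frac12H^1(K)$ the density of $X$. A *$\mathbb Y$-cone* is a union of three half planes that meet at $120^\circ$ along a line, its spine. We quote three facts; the first is needed just to state the theorem.

- $K$ is a finite union of great circles and arcs of great circles. They are disjoint, except that each end of an arc is shared by exactly three arcs, which meet there at $120^\circ$ [D1, Proposition 14.1].
- Planes have density $\pi$, $\mathbb Y$-cones have density $3\pi/2$, and all other minimal cones have larger density [D1, Lemma 14.12].
- In $\mathbb R^3$ the only other minimal cones are the cones over the edges of regular tetrahedra centered at the origin (Lamarle, Heppes, Taylor; see [Ta]).

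Let $V_0$ be the set of triple points of $K$. Choose a finite set of vertices $V\supset V_0$ which cuts $K$ into *edges* of length at most $9\pi/10$. For $\varphi:V\to\partial B$ close to the inclusion, replace each edge, with ends $v$ and $v'$, by the shortest geodesic from $\varphi(v)$ to $\varphi(v')$. This gives a net $K_\varphi$, whose length $L(\varphi)$ is a real-analytic function of $\varphi$. Let $X_\varphi$ be the cone over $K_\varphi$. A *deformation* is a Lipschitz map $F:\mathbb R^n\to\mathbb R^n$ that is the identity outside $B$ and maps $B$ into itself.

**Definition 2.1.** $X$ has the *full length property* if, for some choice of $V$ and $C_1\ge1$, and for every $\varphi$ close enough to the inclusion, there is a deformation $F$ such that
$$H^2(F(X_\varphi\cap B))\le\tfrac12L(\varphi)-C_1^{-1}\big(L(\varphi)-2\Theta\big)_+.\tag{2.2}$$

When $L(\varphi)\le2\Theta$ one can take $F=\mathrm{id}$. So this is Definition 2.10 of [D2], except that we allow more choices of $V$. The next statement is proved in Section 9.

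**Proposition 2.3.** *Planes, $\mathbb Y$-cones and tetrahedral cones have the full length property in every $\mathbb R^n$.*

Its proof uses the following form of Lemma 10.23 in [D2].

**Lemma 2.4.** *For any minimal cone $X$ there is $c>0$ such that, for $\varphi$ close to the inclusion, some deformation $F$ satisfies $H^2(F(X_\varphi\cap B))\le\frac12L(\varphi)-c|\nabla L(\varphi)|^2$.*

*Proof.* The gradient of $L$ in the variable $\varphi(v)$ is $-\sigma_v$, where $\sigma_v$ is the sum of the unit tangents to the edges that leave $\varphi(v)$. Choose $v$ with $|\sigma_v|$ largest. Let $\zeta\ge0$ be a fixed smooth function, equal to $1$ near $v/2$ and supported in a small ball around $v/2$. By the divergence theorem on each face, the first variation of $X_\varphi$ along the field $\zeta\sigma_v$ is $-|\sigma_v|^2\int_0^1\zeta(t\varphi(v))\,dt$. Hence $F=\mathrm{id}+\lambda\zeta\sigma_v$ saves an area at least $(c\lambda-C\lambda^2)|\sigma_v|^2$. Take $\lambda$ small. $\square$

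We shall use twice the Lipschitz map $R:\mathbb R^k\to\mathbb R^k$ given by
$$R(s)_i=\Big(s_i-\max_{j\ne i}\,(s_j)_+\Big)_+.\tag{2.5}$$
At most one coordinate of $R(s)$ is nonzero, and $0\le R(s)_i\le(s_i)_+$. If $s_i\ge0$ and $s_j\le0$ for all $j\ne i$, then $R(s)=s_i\mathbf e_i$, where $(\mathbf e_i)$ is the standard basis.

The first use is a retraction on $K$. Let $v\in V_0$, with unit tangents $\tau_1,\tau_2,\tau_3$, and identify $s\mathbf e_i$ with the point $v\cos s+\tau_i\sin s$ of $K$. For $x$ near $v$, set $\Pi(x)=R(s_1,s_2,s_3)$, where $s_i=\arctan(x\cdot\tau_i/x\cdot v)$. Where only $s_i$ is positive, this is the nearest point projection on the $i$-th arc. So $\Pi$ extends, by the nearest point projection, to a Lipschitz retraction from a neighborhood of $K$ onto $K$. If $\operatorname{dist}(x,K)\le\varepsilon$ and $\varepsilon$ is small, then
$$|\Pi(x)-x|\le C\varepsilon,\ \text{ and $\Pi$ is $(1+C\varepsilon)$-Lipschitz near $x$ unless }\operatorname{dist}(\Pi(x),V_0)\le C\varepsilon.\tag{2.6}$$

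## 3. Density, blow-up limits, and a gluing lemma

From now on $E$ is reduced and almost minimal in $U$, with $h(r)\le Cr^\alpha$ for small $r$. We may assume that $\alpha\le1$. We quote the following facts.

The set $E$ is rectifiable. If $x\in E$, $B(x,2r)\subset U$ and $h(2r)$ is small enough, then
$$C^{-1}\le\theta(x,r)\le C\tag{3.1}$$
([D1, Section 2 and Lemma 2.15], after Almgren and [DS]). In the same range of radii,
$$\theta(x,r)\exp\Big(C\int_0^rh(2t)\frac{dt}t\Big)\ \text{ is nondecreasing in }r\tag{3.2}$$
[D1, Proposition 5.24], so $d(x)$ exists. These constants depend only on $n$. Blow-up limits exist by compactness, and by [D1, Proposition 7.31]
$$\text{every blow-up limit of $E$ at $x$ is a minimal cone of density }d(x).\tag{3.3}$$

We use almost minimality in one form only. If $\overline B\subset U$ and $g:(E\cap B)\cup\partial B\to\mathbb R^n$ is Lipschitz and fixes the points of $\partial B$, then
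$$H^2(E\cap B)\le H^2(g(E\cap B))+9h(3).\tag{3.4}$$
To see this, extend $g$ to a Lipschitz map on $\overline B$, compose it with the projection on $\overline B$, and extend by the identity. Then apply (1.3) to the linear homotopy, with $\delta=3$.

Set $S_r=E\cap\partial B(0,r)$. Call a radius $r$ with $\overline B(0,r)\subset U$ *good* if $H^1(S_r)<\infty$ and
$$\lim_{s\to0^+}\frac1s\int_{r-s}^r\int_{S_t}\zeta\,dH^1dt=\int_{S_r}\zeta\,dH^1\quad\text{for every continuous }\zeta.\tag{3.5}$$
Almost every such radius is good. Indeed $H^1(S_t)$ is locally integrable by the coarea formula, and it suffices to apply Lebesgue's differentiation theorem to a countable dense family of functions $\zeta$ that contains $1$.

The next lemma isolates the thin layer argument of [D2, Lemma 9.42].

**Lemma 3.6.** *Suppose that $1$ is good, and let $N$ be an open neighborhood of $S=S_1$. Let $G:N\times[0,1]\to\mathbb R^n$ be locally Lipschitz, with $G(\cdot,0)$ constant and $q=G(\cdot,1)$ locally $M$-Lipschitz, $M\ge1$. Then*
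$$H^2(E\cap B)\le H^2\big(G(N\times[0,1])\big)+M\int_S|q(x)-x|\,dH^1(x)+9h(3).\tag{3.7}$$

*Proof.* For small $s>0$, $N$ contains $E\cap\{1-2s\le|x|\le1\}$. Define $g$ on $E\cap B$ by
$$g(x)=\begin{cases}x+\dfrac{1-|x|}s\,(q(x)-x)&\text{if }1-s\le|x|<1,\\[2mm] G\Big(x,\dfrac{|x|-1+2s}s\Big)&\text{if }1-2s\le|x|\le1-s,\end{cases}$$
and by the constant $G(\cdot,0)$ for $|x|\le 1-2s$. Extended by the identity on $\partial B$, this map is locally Lipschitz on a compact set, so (3.4) applies.

Only the image of $A_s=E\cap\{1-s\le|x|<1\}$ needs an estimate. At almost every $x\in A_s$, choose an orthonormal basis $(\tau,\tau')$ of the tangent plane with $\tau\perp x$. Then $|\partial_\tau g|\le M$ and $|\partial_{\tau'}g|\le M+s^{-1}|q(x)-x|\,J$, where $J=|\tau'\cdot x|/|x|$ is the coarea factor of $|x|$ on $E$. The area and coarea formulas give
$$H^2(g(A_s))\le M^2H^2(A_s)+\frac Ms\int_{1-s}^1\int_{S_t}|q(x)-x|\,dH^1dt.$$
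Let $s\to0$ and use (3.5). $\square$

## 4. The main inequality and the decay it produces

Here is the epiperimetric inequality. It is proved in Sections 5 and 6.

**Theorem 4.1.** *Let $X$ be a full length minimal cone. There are $\varepsilon_0>0$, depending on $X$, and $a\in(0,1/2]$, depending only on $C_1$, with the following property. Suppose that $1$ is a good radius and that*
$$\operatorname{dist}(\cdot,K)\le\varepsilon_0\text{ on }S=E\cap\partial B,\qquad|H^2(E\cap B)-\Theta|\le\varepsilon_0,\qquad h(3)\le\varepsilon_0.\tag{4.2}$$
*Then, with $e=\frac12H^1(S)-\Theta$,*
$$H^2(E\cap B)-\Theta\le e-a\,e_++9h(3).\tag{4.3}$$

Say that $E$ is *$\varepsilon$-close to a set $Z$ in $B(x,r)$* if $B(x,r)\subset U$, $d_{x,r}(E,Z)\le\varepsilon$, and $h(t)\le\varepsilon(t/r)^\alpha$ for $t\le r$.

**Theorem 4.4.** *Let $X$ be a full length minimal cone. There are $\varepsilon_1$ and $C$, depending on $X$ and $\alpha$, and $\beta>0$, depending only on $C_1$ and $\alpha$, with the following property. Suppose that $x\in E$, $d(x)\ge\Theta$, and $E$ is $\varepsilon$-close to $x+X$ in $B(x,r_0)$, with $0<\varepsilon\le\varepsilon_1$. Then $d(x)=\Theta$, $E$ has a unique blow-up limit $X_0$ at $x$, and*
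$$d_{x,r}(E,x+X_0)\le C(\varepsilon r/r_0)^\beta\quad\text{for }0<r\le r_0.\tag{4.5}$$

*Proof.* We may take $x=0$ and $r_0=10$. Set $f(r)=\theta(0,r)-\Theta$ and $E_r=r^{-1}E$. The set $E_r$ is almost minimal with gauge $h(r\,\cdot)$.

*Step 1: $f$ is small.* By (3.1) and the coarea formula, there is a good $r_1\in(1,2)$ with $H^1(S_{r_1})\le C$. Lemma 3.6, applied to $E_{r_1}$ and $G(x,t)=t\,\Pi(x)$, gives $f(r_1)\le C\varepsilon$. By (3.2) and $d(0)\ge\Theta$,
$$-C\varepsilon s^\alpha\le f(s)\le f(t)+C\varepsilon t^\alpha\le C'\varepsilon\quad\text{for }0<s\le t\le1.\tag{4.6}$$

*Step 2: $f$ controls the motion of $E_r$.* For $r\le1$, let $\mu_r=H^2|_{E_r}$, let $x^\perp$ be the component of $x$ normal to $E_r$ at $x$, and set
$$D(r)=\int_{B(0,1/2)}|x^\perp|^2d\mu_r+\varepsilon r^\alpha.$$
We claim that for $0<s\le t\le1$,
$$\int_0^tD(r)\frac{dr}r\le Cf(t)_++C(\varepsilon t^\alpha)^{1/2},\tag{4.7}$$
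$$d_{0,1/4}(E_s,E_t)^3\le C\int_s^tD(r)^{1/2}\frac{dr}r.\tag{4.8}$$

Let $\zeta$ be $C^1$ and vanish outside $B$, with $|\nabla\zeta|\le2$. The tangential divergence of $\zeta(x)x$ is $2\zeta+(x-x^\perp)\cdot\nabla\zeta$. Apply (3.4) to $E_r$ and $g(x)=x\pm\lambda\zeta(x)x$, with $\lambda=(\varepsilon r^\alpha)^{1/2}$, and expand the Jacobian. This shows that the integral of the divergence against $\mu_r$ is $O(\lambda)$. Therefore
$$r\frac d{dr}\int\zeta\,d\mu_r=-\int(2\zeta+x\cdot\nabla\zeta)\,d\mu_r=-\int x^\perp\cdot\nabla\zeta\,d\mu_r+O\big((\varepsilon r^\alpha)^{1/2}\big).\tag{4.9}$$

First take $\zeta=(1-|x|^2)_+^2$. Then $-x^\perp\cdot\nabla\zeta=4(1-|x|^2)_+|x^\perp|^2$, and
$$\int\zeta\,d\mu_r=\frac\Theta3+\int_0^14u^3(1-u^2)f(ur)\,du.$$
Integrating (4.9) against $dr/r$ and using (4.6), we get (4.7).

Next let $y\in E_s\cap B(0,1/4)$ and $\delta=\operatorname{dist}(y,E_t)\le|y|$. If $\delta>0$, take $\zeta\ge0$ supported in $B(y,\delta)$, with $\zeta\ge\delta/2$ on $B(y,\delta/2)$. Then $\int\zeta\,d\mu_t=0$, while $\int\zeta\,d\mu_s\ge C^{-1}\delta^3$ by (3.1). The right side of (4.9) is $O(D(r)^{1/2})$ by Cauchy–Schwarz, so $\delta^3$ is bounded as in (4.8). The same argument works with $E_s$ and $E_t$ exchanged, and (4.8) follows.

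*Step 3: decay.* Call $\rho\in(0,1/8]$ *admissible* if $E_r\cap\partial B$ lies within $\varepsilon_0$ of $K$ for all $r\in[\rho,1]$. If $\varepsilon_1$ is small, $1/8$ is admissible.

Let $\rho$ be admissible. By (4.6), Theorem 4.1 applies to $E_r$ for almost every $r\in[\rho,1]$. With $e(r)=H^1(S_r)/2r-\Theta$, it gives $f\le(1-a)e+C\varepsilon r^\alpha$. The coarea formula gives $rf'\ge2(e-f)$ almost everywhere. Hence
$$rf'\ge bf-C\varepsilon r^\alpha,\qquad b=\frac{2a}{1-a}.$$
We decrease $a$ if needed so that $b\le\alpha/2$. Since $r^2\theta(0,r)$ is nondecreasing, the singular part of the derivative of $f$ is nonnegative. We may therefore integrate the inequality for $(r^{-b}f)'$, and we get $f(r)\le C\varepsilon r^b$ on $[\rho,1]$.

By (4.7) and Cauchy–Schwarz, $\int_{t/2}^tD^{1/2}\,dr/r\le C\varepsilon^{1/4}t^{b/2}$ for $t\in[\rho,1]$. Sum over dyadic intervals and use (4.8). With $\beta=b/6$, we obtain
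$$d_{0,1/4}(E_s,E_t)\le C(\varepsilon t)^\beta\quad\text{for }\rho\le s\le t\le1,\tag{4.10}$$
where $C$ does not depend on $\rho$.

For $r\in[\rho/8,\rho]$, take $s=8r$ and $t=1$ in (4.10). It shows that $E_r\cap\partial B$ lies within $C\varepsilon^\beta$ of $K$. So $\rho/8$ is admissible if $\varepsilon_1$ is small. By induction, our estimates hold at all scales, and in particular $d(0)=\Theta$.

Let $X_0$ be a blow-up limit. Letting $s\to0$ in (4.10) along the corresponding sequence gives (4.5) for $r\le1/4$, and hence the uniqueness of $X_0$. The cones $X$ and $X_0$ are then within $C\varepsilon^\beta$ of each other in $B$, which gives (4.5) for $1/4\le r\le10$. $\square$

## 5. A net of curves for the slice

In this section and the next we assume (4.2) and write $\varepsilon=\varepsilon_0$. Constants may depend on $X$, and $\varepsilon$ is as small as we need. If $e\ge2\varepsilon$, then (4.3) follows from (4.2), because $a\le1/2$. So we assume that
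$$H^1(S)\le H^1(K)+4\varepsilon.\tag{5.1}$$

All the topological information on $S$ comes from the next lemma.

**Lemma 5.2.** *Every continuous map $S\to K$ that is homotopic to $\Pi|_S$ is onto.*

*Proof.* Otherwise there is a homotopy $G:S\times[0,1]\to K$ such that $G(\cdot,1)=\Pi$ and the compact set $G(S\times\{0\})$ misses a subarc of some edge. By stretching this subarc over the edge, we may assume that the whole open edge is missed.

Approximate $G$ uniformly by a Lipschitz map $G':\mathbb R^n\times[0,1]\to\mathbb R^n$, and replace $G$ by $\Pi\big(G'(x,t)-G'(x,1)+\Pi(x)\big)$. On a neighborhood of $S$, this is a Lipschitz homotopy in $K$ from $\Pi$ to a map that misses the middle half $I$ of the edge. Continue it by the radial contraction to the origin. The total image lies in the union of $K$ and the part in $B$ of the cone over $K\setminus I$. By Lemma 3.6, (2.6), (4.2) and (5.1),
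$$\Theta-\varepsilon\le\Theta-\tfrac12H^1(I)+C\varepsilon,$$
which is false for small $\varepsilon$. $\square$

**Lemma 5.3.** *We can cut $K$, at finitely many points outside $V_0$, into closed arcs and tripods $K_j$ of length at most $C\varepsilon$, so that each cut point has exactly one preimage in $S$ under $\Pi$. The sets $S^j=S\cap\Pi^{-1}(K_j)$ satisfy $H^1(S^j)\le C\varepsilon$, and the preimages of the ends of $K_j$ lie in a single connected component of $S^j$.*

*Proof.* For $t\in K$, let $m(t)$ be the minimum of $2$ and the number of points of $S\cap\Pi^{-1}(t)$. By Lemma 5.2, $m\ge1$. An $M$-Lipschitz map multiplies length, counted with multiplicity, by at most $M$ [Fe, 2.10.11]. So (2.6) gives
$$H^1(S\cap\Pi^{-1}(A))\ge\int_Am\,dH^1-C\varepsilon\quad\text{for every Borel set }A\subset K.$$
With $A=K$, (5.1) shows that $H^1(\{m=2\})\le C\varepsilon$, so the cut points can be chosen as stated. With $A=K\setminus K_j$, it shows that $H^1(S^j)\le C\varepsilon$.

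Let $t_1,\dots,t_k$ be the ends of $K_j$ and $z_1,\dots,z_k$ their preimages. Suppose the $z_i$ are not all in one component of $S^j$. Since $k\le3$, one of them, say $z_1$, lies in a component that contains no other. Since $S^j$ is compact, it has an open and closed subset $S'$ that contains $z_1$ and no other $z_i$.

Let $K'$ be the arc of $K_j$ from $t_2$ to $t_k$ (a point if $k=2$), and let $\varrho:K_j\to K'$ be a retraction. Define
$$p=t_1\text{ on }S',\qquad p=\varrho\circ\Pi\text{ on }S^j\setminus S',\qquad p=\Pi\text{ on }S\setminus S^j.$$
The set $S^j$ meets the other pieces only at the $z_i$, where $p=\Pi$. So $p$ is continuous. It is homotopic to $\Pi$, by moving at constant speed from $\Pi(x)$ to $p(x)$ in the tree $K_j$. But it misses the points of $K_j\setminus K'$ other than $t_1$, which contradicts Lemma 5.2. $\square$

Thus $S^j$ contains a tree that joins the $z_i$. That tree need not be a Lipschitz retract, so we choose a better one.

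**Lemma 5.4.** *Let $A\subset\partial B$ be compact, with $H^1(A)<\infty$, and let $z_1,\dots,z_k$, $k\in\{2,3\}$, lie in one component of $A$. There are a tree $T=\bigcup_i[0,\ell_i]\,\mathbf e_i\subset\mathbb R^k$, with $\ell_i\ge0$, and maps $\gamma:T\to\partial B$ and $p:\mathbb R^n\to T$ with absolute Lipschitz constants, such that $\gamma(\ell_i\mathbf e_i)=z_i$, $p\circ\gamma=\mathrm{id}$, and $\Gamma=\gamma(T)$ satisfies*
$$H^1(A\setminus\Gamma)\le2\big(H^1(A)-H^1(\Gamma)\big).\tag{5.5}$$

*Proof.* Let $\omega=1$ on $A$ and $\omega=2$ on $\partial B\setminus A$. Let $d_\omega(x,x')$ be the infimum of $\int\omega\,ds$ over rectifiable paths from $x$ to $x'$ in $\partial B$. Then $|x-x'|\le d_\omega(x,x')\le\pi|x-x'|$, and shortest paths exist because $\omega$ is lower semicontinuous.

Let $y$ minimize $\sum_id_\omega(\cdot,z_i)$ on $\partial B$, and set $\ell_i=d_\omega(y,z_i)$. Let $s\mapsto\gamma(s\mathbf e_i)$ be a shortest path from $y$ to $z_i$, parameterized by weighted length.

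Set $s_i(x)=\ell_i-d_\omega(x,z_i)$. The choice of $y$ says that $\sum_is_i\le0$ on $\partial B$. At $x=\gamma(s\mathbf e_i)$ we have $s_i=s$, and $s_j\ge-s$ for $j\ne i$ by the triangle inequality. Since $k\le3$, this forces $s_j\le0$ for each $j\ne i$. Extend the $s_i$ to Lipschitz functions on $\mathbb R^n$ with $s_i\le\ell_i$, and set $p=R(s_1,\dots,s_k)$, with $R$ as in (2.5). Then $p$ takes values in $T$, and $p\circ\gamma=\mathrm{id}$.

A continuum of finite length is arcwise connected [Fa, Lemma 3.12]. Join $z_1$ to $z_2$ by a simple arc in $A$. If $k=3$, also follow a simple arc in $A$ from $z_3$ until it meets the first one. Comparing with this tree gives $\sum\ell_i\le H^1(A)$. Since $\gamma$ is injective,
$$2H^1(\Gamma)-H^1(\Gamma\cap A)=\sum_i\ell_i\le H^1(A),$$
which is (5.5). $\square$

We now assemble the trees. The result says that any filling of the resulting net bounds the area of $E$.

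**Proposition 5.6.** *There is a Lipschitz map $\gamma:K\to\partial B$, with constant speed on each edge and total length $\Lambda\le H^1(S)$, such that $|\gamma(v)-v|\le C\varepsilon$ for $v\in V$ and the following holds. If $u:K\times[0,1]\to\mathbb R^n$ is Lipschitz, $u(\cdot,1)=\gamma$ and $u(\cdot,0)$ is constant, then*
$$H^2(E\cap B)\le H^2\big(u(K\times[0,1])\big)+C\varepsilon\big(H^1(S)-\Lambda\big)+9h(3).\tag{5.7}$$

*Proof.* Apply Lemma 5.4 to each $S^j$, and call the results $T_j,\gamma_j,p_j,\Gamma_j$. By (5.5), $H^1(\Gamma_j)\le H^1(S^j)\le C\varepsilon$. So $K_j\cup S^j\cup\Gamma_j$ has diameter at most $C\varepsilon$.

Glue the abstract trees $T_j$ at their points $\ell_i\mathbf e_i$, in the same pattern as the $K_j$. A tripod may have one trivial leg, but the $T_j$ that come from arcs are nontrivial segments. So the glued graph is piecewise linearly homeomorphic to $K$. We identify it with $K$ in such a way that each $v\in V$ lies in a $T_j$ for which $v\in K_j$.

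The $\gamma_j$ then define a map $\gamma$ on $K$, not necessarily injective, with $|\gamma(v)-v|\le C\varepsilon$ on $V$. Its length is $\Lambda=\sum H^1(\Gamma_j)\le H^1(S)$. Its speed is bounded above and below, so a biLipschitz change of the identification makes it constant on each edge.

The map $q_j=\gamma_j\circ p_j$ fixes the points of $\Gamma_j$ and moves those of $S^j$ by at most $C\varepsilon$. By (5.5),
$$\sum_j\int_{S^j}|q_j(x)-x|\,dH^1\le C\varepsilon\sum_jH^1(S^j\setminus\Gamma_j)\le C\varepsilon\big(H^1(S)-\Lambda\big).\tag{5.8}$$

It remains to patch the $p_j$. The compact sets $S^j$ meet only at the finitely many preimages $z$ of the cut points, where the corresponding $p_j$ agree. For small $\sigma>0$, let $c_\sigma:\mathbb R^n\to\mathbb R^n$ be a $2$-Lipschitz map that collapses each $B(z,\sigma)$ to $z$ and moves points by at most $\sigma$. On small enough neighborhoods of the $S^j$, the maps $p_j\circ c_\sigma$ agree on the overlaps. They define a locally Lipschitz map $p$ from a neighborhood of $S$ to $K$.

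Apply Lemma 3.6 to $G(x,t)=u(p(x),t)$. Near $S^j$ we have $G(\cdot,1)=q_j\circ c_\sigma$, so $M$ is an absolute constant. Let $\sigma\to0$ and use (5.8). $\square$

## 6. Filling the net and the proof of Theorem 4.1

**Lemma 6.1.** *There are an absolute constant $\kappa\in(0,1)$ and a Lipschitz function $\chi$ on $[0,1]$, with $\chi=0$ on $[0,\kappa]$ and $\chi(1)=1$, with the following property. Let $g:[0,l]\to\partial B$ be a geodesic of unit speed, with $0<l\le10\pi/11$. Let $\gamma:[0,l]\to\partial B$ have the same ends, constant speed, and length $\ell$. Then the map*
$$u(t,r)=r\,g(t)+\chi(r)\big(\gamma(t)-g(t)\big)\tag{6.2}$$
*satisfies*
$$H^2\big(u([0,l]\times[\kappa,1])\big)\le(1-\kappa^2)\frac l2+0.24\,\frac{\ell^2-l^2}l.\tag{6.3}$$

*Proof.* Set $w=\gamma-g$, $W_0=\int_0^l|w|^2$ and $W_1=\int_0^l|w'|^2$. Since $|\gamma|=|g|=1$, we have $2g\cdot w=-|w|^2$. Since $g''=-g$ and $w$ vanishes at both ends,
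$$2\int g'\cdot w'=2\int g\cdot w=-W_0.$$
In particular $\ell^2/l=\int|\gamma'|^2=l+W_1-W_0$. The same identities give the Dirichlet energy of $u$ in polar coordinates:
$$\frac12\int_0^1\!\!\int_0^l\Big(|\partial_ru|^2+\frac{|\partial_tu|^2}{r^2}\Big)r\,dt\,dr=\frac l2+\frac{W_1}2\int_0^1\frac{\chi^2}r\,dr+\frac{W_0}2\Big(\int_0^1r\chi'^2\,dr-1\Big).\tag{6.4}$$
Here the cross terms contributed $-\frac12W_0\int_0^1(r\chi)'\,dr=-\frac12W_0$.

Wirtinger's inequality gives $W_1\ge(\pi/l)^2W_0\ge1.21\,W_0$. Hence $W_0\le5(W_1-W_0)$ and $W_1\le6(W_1-W_0)$. If $\chi$ were $r^{1.1}$, the last two terms of (6.4) would add up to
$$\frac{W_1-0.99\,W_0}{4.4}\le\frac{1.05}{4.4}(W_1-W_0)\le0.239\,(W_1-W_0).$$
We take $\chi=(r^{1.1}-\kappa^{1.1})_+/(1-\kappa^{1.1})$ instead. The two integrals of $\chi$ in (6.4) tend to their previous values as $\kappa\to0$. So for a small absolute $\kappa$, the energy is at most $l/2+0.24(W_1-W_0)$.

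The region $r\le\kappa$ contributes $\kappa^2l/2$ to the energy. On the rest, the energy bounds the area of the image. This proves (6.3). $\square$

*Proof of Theorem 4.1.* Take $\gamma$ from Proposition 5.6, and set $\varphi=\gamma|_V$ and $L=L(\varphi)$. Since $\varphi$ is within $C\varepsilon$ of the inclusion, there is a deformation $F$ as in (2.2). Moreover
$$L\le\Lambda\le H^1(S)\le L+C\varepsilon$$
by (5.1). So on each edge, the lengths $l$ of the geodesic and $\ell$ of $\gamma$ satisfy $C^{-1}\le l\le10\pi/11$ and $0\le\ell-l\le C\varepsilon$. The last term of (6.3) is thus at most $0.49(\ell-l)$.

Let $g:K\to K_\varphi$ extend $\varphi$, with constant speed on each edge. Define $u$ on $K\times[\kappa,1]$ by (6.2), one edge at a time. For $r\le\kappa$, set $u(t,r)=\kappa F(r\,g(t)/\kappa)$. These definitions match at the vertices and at $r=\kappa$, and $u(\cdot,0)$ is constant. By (6.3) and (2.2),
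$$H^2\big(u(K\times[0,1])\big)\le\frac L2+0.49(\Lambda-L)-\frac{\kappa^2}{C_1}(L-2\Theta)_+.$$
Insert this in (5.7), where we may assume $C\varepsilon\le0.49$. We get
$$H^2(E\cap B)\le\frac12H^1(S)-\frac1{100}\big(H^1(S)-L\big)-\frac{\kappa^2}{C_1}(L-2\Theta)_++9h(3).\tag{6.5}$$
Since $2e_+\le(H^1(S)-L)+(L-2\Theta)_+$, (4.3) holds with $a=2\min(10^{-2},\kappa^2/C_1)$. $\square$

## 7. The parameterization and the proof of Theorem 1.5

By Proposition 2.3, Theorem 4.4 applies to planes and $\mathbb Y$-cones, with constants that depend only on $n$ and $\alpha$. By (3.3), every $y\in E$ satisfies $d(y)=\pi$ or $d(y)\ge3\pi/2$. We start with the flat case.

**Lemma 7.1.** *There are $\varepsilon_2,\beta,C>0$, depending only on $n$ and $\alpha$, with the following property. Suppose $E$ is $\varepsilon$-close in $B(x,r)$ to an affine plane $P$ through $x$, with $\varepsilon\le\varepsilon_2$. Then $d=\pi$ on $E\cap B(x,r/2)$, and $E$ coincides in $B(x,r/4)$ with the graph of a $C^1$ function $u:P\cap B(x,r/4)\to P^\perp$ such that*
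$$|u|\le\varepsilon r,\qquad|Du|\le C\varepsilon^\beta,\qquad|Du(z)-Du(z')|\le C(\varepsilon|z-z'|/r)^\beta.\tag{7.2}$$

*Proof.* For $y\in E\cap B(x,r/2)$, apply Theorem 4.4 in $B(y,r/2)$ with the plane parallel to $P$. We get $d(y)=\pi$. So the blow-up limit at $y$ is a plane $P_y$, and
$$d_{y,s}(E,y+P_y)\le C(\varepsilon s/r)^\beta\quad\text{for }s\le r/2.\tag{7.3}$$
Taking $s=r/2$, we see that $P_y$ makes an angle at most $C\varepsilon^\beta$ with $P$. If $y'$ is another such point, the angles of $P_y$ with $y'-y$ and with $P_{y'}$ are at most $C(\varepsilon|y-y'|/r)^\beta$. This follows from (7.3) with $s=2|y-y'|$ when $|y-y'|\le r/4$, and from the closeness to $P$ otherwise. So $E\cap B(x,r/2)$ is the graph of a Lipschitz function $u$ over a set $A\subset P$.

Suppose that some $z\in P\cap B(x,r/4)$ is not in $A$. It lies within $\varepsilon r$ of $A$, and has a nearest point $z'\in A$. Let $y\in E$ lie above $z'$. Since $y+P_y$ projects onto $P$, (7.3) with $s$ small gives points of $A$ closer to $z$ than $z'$, a contradiction.

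Thus $u$ is defined on the whole disk. By (7.3) it is differentiable, with tangent planes $P_y$, and (7.2) follows. $\square$

In particular the points of density $\pi$ form an open subset of $E$, which is a $C^1$ surface. Singular points are found by a parity argument, as in [Si2] and [D1, Proposition 16.24].

**Lemma 7.4.** *Let $Y$ be a $\mathbb Y$-cone and $v$ a unit vector in its spine. If $E$ is $\varepsilon$-close to $x+Y$ in $B(x,10r)$ and $\varepsilon$ is small enough, there is $y\in E\cap\overline B(x,r)$ with $(y-x)\cdot v=0$ and $d(y)>\pi$.*

*Proof.* Take $x=0$ and $r=1$, and suppose there is no such $y$. Set $g(y)=(y\cdot v,|y|^2)$ and $\Omega=(-\sigma,\sigma)\times(-2,1+\sigma)$. For small $\sigma$, the set $M=E\cap g^{-1}(\Omega)$ is a $C^1$ surface without boundary, and $g:M\to\Omega$ is proper. So $g$ has a degree modulo $2$. This degree is $0$, because $(0,-1)$ has no preimage.

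On the other hand, the sphere $g^{-1}(0,1)$ meets $Y$ transversally at three points, one in each face. By Lemma 7.1, applied around these points, it meets $E$ transversally at exactly three points. So the degree is $1$, a contradiction. $\square$

We use Whitney's theorem in the following form [St, Chapter VI, Theorem 4]. Let $\psi$ map a compact subset of $\mathbb R^n$ to $\mathbb R^n$, and let linear maps $A_y$ be given on that set, with
$$|\psi(y')-\psi(y)-A_y(y'-y)|\le C|y'-y|^{1+\beta},\qquad|A_{y'}-A_y|\le C|y'-y|^\beta.\tag{7.5}$$
Then $\psi$ has a $C^{1,\beta}$ extension to $\mathbb R^n$ whose differential at each such $y$ is $A_y$.

*Proof of Theorem 1.5.* Take $x=0$. Let $X$ be a blow-up limit with the full length property; when $n=3$, any one will do, by Proposition 2.3. By (3.3), $d(0)=\Theta$. So Theorem 4.4 applies at a small radius of the sequence that defines $X$. It shows that $X$ is the only blow-up limit, and that
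$$d_{0,r}(E,X)\le Cr^\beta\quad\text{for small }r.\tag{7.6}$$

From now on all points are close to the origin and all radii are small. The constants $c$ and $C$ may depend on $E$. We keep $\beta\le\alpha$, so the condition on $h$ in the definition of $Cr^\beta$-closeness at scale $r$ is automatic. We shall twice replace $\beta$ by $\beta\beta'$, where $\beta'$ is the exponent for $\mathbb Y$-cones or planes.

Set $\Sigma=\{0\}\cup\{y\in E:d(y)>\pi\}$, which is closed in $U$. For a minimal cone $Z$, let $\Sigma_Z$ be the union of the origin and the rays through the triple points. If $Z$ is $X$ or a $\mathbb Y$-cone, and $z\in Z\setminus\Sigma_Z$, then $Z$ coincides with a plane in $B(z,c\operatorname{dist}(z,\Sigma_Z))$. It follows that if $d(y')>\pi$ and $s=|y'-y|$, then
$$d_{y,4s}(E,y+Z)\le Cs^\beta\quad\text{implies}\quad\operatorname{dist}(y'-y,\Sigma_Z)\le C's^{1+\beta}.\tag{7.7}$$
Indeed, otherwise $y+Z$ is flat in a ball centered at its point nearest to $y'$, whose radius is a large multiple of $s^{1+\beta}$. Lemma 7.1 then gives $d(y')=\pi$.

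*Step 1: we straighten $\Sigma$ and the tangent cones along it.* For $v\in V_0$, let $Y_v$ be the $\mathbb Y$-cone that coincides with $X$ in the balls $B(tv,ct)$, $t>0$.

Let $y\in\Sigma\setminus\{0\}$. By (7.6) and (7.7), there is a unique $v\in V_0$ such that $y$ is within $C|y|^{1+\beta}$ of the ray through $v$. (If $V_0$ is empty, there is no such $y$.) Set $\psi(y)=(y\cdot v)v$.

The set $E$ is $C|y|^\beta$-close to $y+Y_v$ in $B(y,c|y|)$, and $d(y)\ge3\pi/2$. By Theorem 4.4, the blow-up limit $Y_y$ at $y$ has density $3\pi/2$, so it is a $\mathbb Y$-cone. Note that $|y|^\beta s/|y|\le s^\beta$ for $s\le|y|$. So, with a new $\beta$, (4.5) gives
$$d_{y,s}(E,y+Y_y)\le Cs^\beta\ \text{ for }s\le c|y|,\qquad d_{0,1}(Y_y,Y_v)\le C|y|^\beta.\tag{7.8}$$

A $\mathbb Y$-cone near $Y_v$ is described by four vectors: the vector $w$ of its spine with $w\cdot v=1$, and the unit vectors $\nu_1,\nu_2,\nu_3$ of its faces that are orthogonal to the spine. They are Lipschitz functions of the cone for $d_{0,1}$, and $\nu_1+\nu_2+\nu_3=0$. Let $A_y$ be the linear map that sends the four vectors of $Y_y$ to those of $Y_v$, and fixes the vectors orthogonal to $Y_v$. Then
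$$A_y(Y_y)=Y_v,\qquad|A_y-I|\le C|y|^\beta,\qquad|\psi(y)-y|\le C|y|^{1+\beta}.\tag{7.9}$$
Also set $\psi(0)=0$ and $A_0=I$.

We check (7.5) for distinct $y,y'\in\Sigma$. Put $s=|y'-y|$. If $s\ge c|y|/10$, then $|y|+|y'|\le Cs$, and (7.9) is enough. Otherwise $y$ and $y'$ have the same $v$. By (7.8) and (7.7),
$$y'-y=tw+O(s^{1+\beta})$$
for some $t$, where $w$ is the spine vector of $Y_y$. So both $\psi(y')-\psi(y)$ and $A_y(y'-y)$ are $tv+O(s^{1+\beta})$. Also, $y'+Y_y$ is within $Cs^{1+\beta}$ of $y+Y_y$. Comparing (7.8) at $y$ and at $y'$ in $B(y',s)$ gives $d_{0,1}(Y_y,Y_{y'})\le Cs^\beta$, and hence $|A_{y'}-A_y|\le Cs^\beta$.

So $\psi$ has a $C^{1,\beta}$ extension $\Psi$ with $D\Psi(0)=I$, which is a diffeomorphism near $0$. Lemma 7.4, applied around $tv$, gives $y\in\Sigma$ with $\psi(y)=tv$, for each $v\in V_0$ and each small $t>0$. Thus $\Psi(\Sigma)=\Sigma_X$ near $0$.

Let $E'$ be the image under $\Psi$ of a small neighborhood of $0$ in $E$. Then
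$$d_{z,s}(E',X)\le Cs^\beta\quad\text{for }z\in\Sigma_X.\tag{7.10}$$
For $s\ge c|z|/10$, this follows from (7.6), since $|\Psi(y)-y|\le C|y|^{1+\beta}$. For smaller $s$, write $z=\Psi(y)$. On $B(y,4s)$, the map $\Psi$ is within $Cs^{1+\beta}$ of the affine map $z+A_y(\cdot-y)$, which sends $y+Y_y$ onto $Y_v$. So (7.10) follows from (7.8).

*Step 2: $E'$ is a graph over $X$.* Write $\rho(x)=\operatorname{dist}(x,\Sigma_X)$. Let $x\in X\setminus\Sigma_X$, put $\rho=\rho(x)$, and let $P$ be the plane of its face. By (7.10), the sets $E'$ and $P$ are within $C\rho^{1+\beta}$ of each other in $B(x,c\rho)$. On this ball, $\Psi^{-1}$ is within $C\rho^{1+\beta}$ of its tangent affine map at $x$. So $E$ is $C\rho^\beta$-close in $B(\Psi^{-1}(x),c\rho/2)$ to the image of $P$ under that affine map.

Apply Lemma 7.1 there, and return by $\Psi$. With new $c$ and $\beta$, we find that $E'$ coincides in $B(x,c\rho)$ with the graph of a function $u:P\cap B(x,c\rho)\to P^\perp$ such that
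$$|u|\le C\rho^{1+\beta},\qquad|Du|\le C\rho^\beta,\qquad|Du(z)-Du(z')|\le C|z-z'|^\beta.\tag{7.11}$$

Since $\rho^{1+\beta}$ is much smaller than $c\rho$, these local functions agree on their overlaps. They define a function $u$ on $X\setminus\Sigma_X$ near $0$, and we set $u=0$ on $\Sigma_X$. By (7.10), each $y\in E'\setminus\Sigma_X$ is within $C\rho(y)^{1+\beta}$ of $X$, so it lies in one of the balls $B(x,c\rho(x))$. Hence $E'=(\mathrm{id}+u)(X)$ near $0$.

Apply Whitney's theorem to $u$. As linear maps, take $Du(x)$ composed with the projection on $P$ for $x\notin\Sigma_X$, and $0$ on $\Sigma_X$. If $|x'-x|<c\rho(x)$, the two points lie in the same flat disk, and (7.5) follows from the last part of (7.11). Otherwise $\rho(x)+\rho(x')\le C|x'-x|$, and the first two parts of (7.11) bound each term of (7.5) separately. So $u$ has a $C^{1,\beta}$ extension with $u(0)=0$ and $Du(0)=0$.

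Finally set $\Phi=\Psi^{-1}\circ(\mathrm{id}+u)$. It is a $C^{1,\beta}$ diffeomorphism between neighborhoods of $0$, under which $X$ corresponds to $E$, and $\Phi(0)=0$, $D\Phi(0)=I$. For small $r$ we have $|\Phi(y)-y|\le10^{-2}r$ on $B(0,2r)$ and $B(0,r)\subset\Phi(B(0,2r))$. Theorem 1.5 follows. $\square$

## 8. What remains without the full length property

The uniqueness of blow-up limits for $n>3$ is left open in general in [D1] and [D2]. For our gauges it follows from (4.7) and (4.8), by the Łojasiewicz argument of [Si1] and [ESV]. A weak full length condition of the kind used below appears in [D2, 13.32].

**Proposition 8.1.** *If $E$ is reduced and almost minimal in $U\subset\mathbb R^n$, with $h(r)\le Cr^\alpha$ for small $r$, then $E$ has a unique blow-up limit at each of its points.*

*Proof.* Let $X$ be any blow-up limit at the given point. Since $L$ is analytic, Łojasiewicz's gradient inequality [Lo] gives $N\in(1,2)$ such that $|L(\varphi)-2\Theta|^N\le C|\nabla L(\varphi)|^2$ near the inclusion. By Lemma 2.4, (2.2) holds with $(L-2\Theta)_+^N$ in place of $(L-2\Theta)_+$, and then so does (6.5). This gives (4.3) with $a\min(e_+,1)^N$ in place of $ae_+$.

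Now follow the proof of Theorem 4.4. Steps 1 and 2 do not change. If $\rho$ is admissible, then almost everywhere on $[\rho,1]$ we have $e\ge f-C\varepsilon r^\alpha$, and so
$$rf'\ge2(e-f)\ge2af_+^N-C\varepsilon r^\alpha.$$
For a large constant $A$, the function $\tilde f=f+A\varepsilon r^\alpha$ is positive and satisfies $r\tilde f'\ge c\tilde f^N$. With $\tau=1+\log(1/r)$, this yields $\tilde f(r)\le C\min(\varepsilon,\tau^{-1/(N-1)})$ on $[\rho,1]$.

Since $1/(N-1)>1$, there is $\eta>0$ such that the right side of (4.7), at $t=r$, is at most $C\varepsilon^\eta\tau^{-1-\eta}$. By Cauchy–Schwarz, the part of $[\rho,1]$ where $2^k\le\tau\le2^{k+1}$ contributes at most $C(\varepsilon2^{-k})^{\eta/2}$ to the integral in (4.8). So (4.10) holds with the right side $C\big(\varepsilon/(1+\log(1/t))\big)^{\eta/6}$. The induction on $\rho$ and the uniqueness follow as before. $\square$

## 9. The standard cones have the full length property

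We prove Proposition 2.3 by extending to all three cones the method used for the tetrahedron in [D2, Lemma 14.27].

Let $\varphi$ be close to the inclusion, and set $\delta=|\nabla L(\varphi)|$. It is enough to find $\psi:V\to\partial B$ with $|\psi-\varphi|\le C\delta$ such that $K_\psi$ is an isometric copy of $K$. Indeed, then $L(\psi)=2\Theta$ and $\nabla L(\psi)=0$. Taylor's formula gives $|L(\varphi)-2\Theta|\le C\delta^2$, and Lemma 2.4 gives (2.2).

At each vertex of $K_\varphi$, the sum of the unit tangents has norm at most $\delta$. So $K_\varphi$ turns by $O(\delta)$ at a vertex with two edges. At a triple point, $|\tau_i+\tau_j|=1+O(\delta)$ for $i\ne j$, so the angles are $2\pi/3+O(\delta)$. We can then correct the three tangents by $O(\delta)$ to get unit tangent vectors with sum zero: keep $\tau_1$, rotate $\tau_2$ in their common plane until the angle is $2\pi/3$, and take the opposite of their sum as the third.

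*Planes.* The closed polygon $K_\varphi$ stays within $C\delta$ of the great circle that contains one of its edges. We get $\psi$ by projecting the vertices on this circle.

*$\mathbb Y$-cones.* Let $v$ and $-v$ be the triple points. The corrected tangents at $\varphi(v)$ determine three great circles, which cross at $120^\circ$ at $\pm\varphi(v)$ and meet nowhere else. Each branch of $K_\varphi$ stays within $C\delta$ of its circle. So $\varphi(-v)$ is within $C\delta$ of all three circles, hence of $-\varphi(v)$. Take $\psi(\pm v)=\pm\varphi(v)$, and project the other vertices on their circles.

*Tetrahedral cones.* Take $V=V_0$. Any three vertices of $K_\varphi$ span a triangle in a great $2$-sphere, with angles $A,A',A''$ equal to $2\pi/3+O(\delta)$. By the spherical law of cosines for angles, the side opposite to $A$ has a length $l$ such that
$$\cos l=\frac{\cos A+\cos A'\cos A''}{\sin A'\sin A''}=-\frac13+O(\delta).$$
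Keep one vertex of $K_\varphi$, and place the other three at distance $\arccos(-1/3)$ from it, in the corrected directions. These four points are the vertices of a regular tetrahedron centered at the origin, and they are within $C\delta$ of the vertices of $K_\varphi$. $\square$
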